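\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\chiB}{\chi_{\mathsf B}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\emphd}[1]{\textbf{#1}}

\title{The Kechris--Solecki--Todor\v{c}evi\'c problem for commuting functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Borel chromatic number of a graph generated by $n$ commuting Borel functions is either at most $2n+1$ or infinite. This settles the commuting case of a problem of Kechris, Solecki, and Todor\v{c}evi\'c, for which the functions were previously assumed to have no fixed points. The same bound holds for a countable commuting family in which at most $n$ members move any one point. It is optimal even for free actions of $\N^n$. The proof converts an arbitrary finite coloring into a $(2n+1)$-coloring by a local rule, so it also applies to continuous and distributed colorings.
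\end{abstract}

\maketitle

\section{Introduction}

A coloring problem can change considerably when the color classes are required to be Borel sets. Graphs generated by functions are the basic examples. Such a graph has small out-degree, but its in-degrees are unrestricted, and the usual greedy arguments need an ordering of the vertices that may have no Borel counterpart. For a graph $G$ on a standard Borel space, a \emphd{Borel $k$-coloring} is a Borel map to a $k$-element set that takes different values at adjacent vertices. The least such $k$ is the \emphd{Borel chromatic number} $\chiB(G)$. We write $\chiB(G)=\aleph_0$ if countably many colors suffice but finitely many do not.

Two cases are classical. Kechris, Solecki, and Todor\v{c}evi\'c \cite{KST} showed that the graph of one Borel function has Borel chromatic number $1$, $2$, $3$, or $\aleph_0$. Palamourdas \cite{Pal} showed that $n$ commuting Borel functions \emph{without fixed points} generate a graph whose Borel chromatic number is at most $2n+1$ whenever it is finite. The hypothesis on fixed points makes every function a graph homomorphism, so that colorings can be pulled back. Without it this fails: if $f_1x\ne x$ but $f_1f_2x=f_2x$, then $f_2$ collapses the edge $\{x,f_1x\}$.

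Meehan and Palamourdas \cite{MP} studied commuting functions with fixed points. Suppose that the Borel chromatic number is finite and that every point has a path to a fixed point of one of the functions. They wrote the space as an increasing union of Borel sets, each of which can be colored with $2n$ colors, and they colored the whole space with $4$ colors when $n=2$. They deduced the bound $2n+1$ for the approximate measure chromatic number. The Borel bound for commuting functions remained open, and we prove it here.

\subsection{Main results}

Let $(f_j)_{j\in I}$ be a family of maps from a set $X$ to itself. The graph \emphd{generated} by the family has the edges $\{x,f_jx\}$ with $f_jx\ne x$. We say that $f_j$ \emphd{moves} $x$ if $f_jx\ne x$, and that the family is \emphd{commuting} if $f_if_j=f_jf_i$ for all $i,j$. No assumption is made on the fibers of the maps, which may be uncountable.

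A graph generated by $n$ functions has an ordinary coloring with $2n+1$ colors. If the functions are Borel, it also has a Borel coloring with countably many colors \cite{KST}. This leads to the following problem; see also the survey \cite{KM}.

\begin{question}[Kechris--Solecki--Todor\v{c}evi\'c \cite{KST}]\label{q:KST}
Does every graph $G$ generated by $n$ Borel functions satisfy $\chiB(G)\in\{1,\ldots,2n+1,\aleph_0\}$?
\end{question}

Palamourdas \cite{Pal} answered this positively for $n=2$, and he bounded the finite values by a quadratic function of $n$ in general. We answer it for commuting functions and all $n$. In fact, only the number of functions that move a given point matters.

\begin{theorem}\label{thm:main}
Let $n\geq1$, and let $G$ be generated by a countable commuting family of Borel maps on a standard Borel space. Assume that every point is moved by at most $n$ members of the family. If $\chiB(G)$ is finite, then
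\[
 \chiB(G)\leq 2n+1.
\]
\end{theorem}

\begin{corollary}\label{cor:n}
Let $G$ be generated by commuting Borel functions $f_1,\ldots,f_n$. If the graph of each single $f_j$ has a Borel $3$-coloring, then $\chiB(G)\leq2n+1$. Otherwise $\chiB(G)=\aleph_0$.
\end{corollary}
\begin{proof}
In the first case, the product of the $n$ colorings is a Borel $3^n$-coloring of $G$, and Theorem~\ref{thm:main} applies. In the second case, the result of \cite{KST} for one function gives a subgraph with no finite Borel coloring.
\end{proof}

The translations by $1,\ldots,n$ on $\Z/(2n+1)\Z$ generate a complete graph, so the bound cannot be lowered. It remains optimal when there is no finite obstruction at all. An action of $\N^n$ is \emphd{free} if $ax=bx$ implies $a=b$ for every point $x$.

\begin{proposition}\label{prop:sharp}
For every $m\in\{2,\ldots,2n+1,\aleph_0\}$, there is a free Borel action of $\N^n$ whose generators generate a bipartite graph $G$ with $\chiB(G)=m$.
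\end{proposition}

Our proof uses commutativity throughout, and it does not decide Question~\ref{q:KST} for arbitrary functions.

\subsection{Local corollaries}

Theorem~\ref{thm:main} follows from a purely combinatorial statement. Take $I\subseteq\N$, and let $M$ be the additive monoid of finitely supported maps $a\colon I\to\N$, with generators $e_j$. A commuting family defines an action of $M$ with $e_jx=f_jx$. Put
\[
 Q_L=\{a\in M:a_j\leq L\text{ for all }j\},
 \qquad A(x)=\{j\in I:f_jx\ne x\}.
\]

\begin{theorem}\label{thm:local}
For all $n,k\geq1$ there are an integer $R=R(n,k)$ and a rule with the following property. Let $(f_j)_{j\in I}$ be a commuting family on a set $X$ with $|A(x)|\leq n$ for all $x$, and let $c\colon X\to\{1,\ldots,k\}$ be a proper coloring of the generated graph. Then applying the rule, at each $x\in X$, to the data
\begin{equation}\label{eq:data}
 \bigl(A(ax),\,c(ax)\bigr)_{a\in Q_R}
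\end{equation}
gives a proper coloring with $2n+1$ colors.
\end{theorem}

The point $ax$ depends only on the coordinates $a_j$ with $j\in A(x)$. Hence \eqref{eq:data} has countably many possible values, and it is a Borel function of $x$ when the maps and $c$ are Borel. Thus Theorem~\ref{thm:local} implies Theorem~\ref{thm:main}. It has two other immediate consequences.

\begin{corollary}
Let $f_1,\ldots,f_n$ be commuting continuous self-maps of a topological space. If their graph has a continuous proper coloring with finitely many colors, then it has one with $2n+1$ colors.
\end{corollary}
\begin{proof}
Since $A(y)=\{j:c(f_jy)\ne c(y)\}$, the data \eqref{eq:data} are locally constant in $x$.
\end{proof}

For the next statement we use the deterministic LOCAL model of distributed computing. The $v$ vertices have distinct identifiers with $O(\log v)$ bits, and each vertex $x$ knows the values $f_jx$ among itself and its neighbors.

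\begin{corollary}
A graph on $v$ vertices generated by $n$ commuting functions can be properly colored with $2n+1$ colors in $O(\log^*v)+O_n(1)$ rounds, regardless of its maximum degree.
\end{corollary}
\begin{proof}
The graph of one function can be $3$-colored in $O(\log^*v)$ rounds \cite{GPS}. Do this for all $n$ functions in parallel, and apply Theorem~\ref{thm:local} with $k=3^n$. Collecting the data \eqref{eq:data} takes at most $nR+1$ further rounds.
\end{proof}

\subsection*{Related work}
Pulling a coloring back along the functions, so that the predecessors of a point receive equal colors, is the shift-down step of Goldberg, Plotkin, and Shannon \cite{GPS}. It is also the basis of the fixed-point-free case \cite{Pal}. Commuting Borel functions have recently been studied through asymptotic dimension, under assumptions on their fibers \cite{SWY,Wang,WYZ,GHZ}. We use no theorem from these papers, but two of our devices have counterparts there, notably in the work of Wang, Yu, and Zhu \cite{WYZ}. One is to move forward by a large element of the monoid in order to imitate inverses. The other is to handle a generic part first, and to choose the scale for the degenerate part afterwards.

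\section{Preliminaries on charts}\label{sec:pre}

Fix $n$, $k$, and $I$. We work with abstract versions of the data seen in the forward orbit of a point. This will allow a point to have predecessors that do not exist in $X$.

\begin{definition}
A \emphd{chart} is a map $w=(A_w,c_w)$ on $M$, where $A_w(a)$ is a subset of $I$ of size at most $n$ and $c_w(a)\in\{1,\ldots,k\}$, such that for all $a\in M$ and $j\in I$:
\begin{enumerate}
\item[(C1)] $A_w(a+e_j)\subseteq A_w(a)$;
\item[(C2)] if $j\notin A_w(a)$, then $w(a+e_j)=w(a)$.
\end{enumerate}
We write $J(w)=A_w(0)$. The map $c_w$ is not required to be a proper coloring.
\end{definition}

By (C1) and (C2), the value $w(a)$ depends only on the coordinates of $a$ in $J(w)$. In the setting of Theorem~\ref{thm:local}, every point $x$ has a chart
\[
 w_x(a)=\bigl(A(ax),c(ax)\bigr).
\]
Here (C1) holds because $f_ix=x$ implies $f_if_jx=f_jx$.

For $q\in M$, define $(\sigma^qw)(a)=w(a+q)$, and put $\sigma_j=\sigma^{e_j}$. These are charts, and $w_{qx}=\sigma^qw_x$. Next, let $\pi_j(a)=a-e_j$ if $a_j\geq1$, and $\pi_j(a)=a$ otherwise. Then
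\begin{equation}\label{eq:pi}
 \pi_j(Q_L)\subseteq Q_L,\qquad
 \pi_j(a+e_i)\in\{\pi_j(a),\ \pi_j(a)+e_i\}\quad(i\in I).
\end{equation}
It follows that $\tau_jw=w\circ\pi_j$ is a chart. It satisfies $\sigma_j\tau_jw=w$ and $J(\tau_jw)=J(w)$.

\begin{definition}
The chart $\tau_jw$ is the \emphd{virtual predecessor} of $w$ in direction $j$. The \emphd{neighbors} of $w$ are the charts $\sigma_jw$ and $\tau_jw$ with $j\in J(w)$. There are at most $2n$ of them.
\end{definition}

\begin{definition}
A direction $j\in I$ is \emphd{$L$-flat} for $w$ if $A_w(a+e_j)=A_w(a)$ for every $a\in Q_L$. Let $T_L(w)$ be the set of directions that are not $L$-flat, and put
\[
 \Phi_L(w)=\sum\bigl\{|A_w(a)|:a\in Q_L\text{ is supported in }J(w)\bigr\}.
\]
\end{definition}

By (C2), we have $T_L(w)\subseteq J(w)$. Also $0\leq\Phi_L(w)\leq n(L+1)^n$.

\begin{lemma}\label{lemma:flat}
For every chart $w$, every $j\in I$, and every $L\geq0$, the following hold.
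\begin{enumerate}
\item $T_L(w)\subseteq T_{L+1}(w)$ and $T_L(\sigma_jw)\subseteq T_{L+1}(w)$.
\item If $j\in T_L(w)$, then $\Phi_L(\sigma_jw)<\Phi_L(w)$.
\item If $q\in Q_L$ is supported on $L$-flat directions, then $J(\sigma^qw)=J(w)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $Q_{L+1}$ contains both $Q_L$ and $Q_L+e_j$.

For (2), let $Q'$ consist of the elements of $Q_L$ supported in $J(w)$. Since $J(\sigma_jw)\subseteq J(w)$, condition (C1) gives
\[
 \Phi_L(\sigma_jw)\leq\sum_{a\in Q'}|A_w(a+e_j)|\leq\sum_{a\in Q'}|A_w(a)|=\Phi_L(w).
\]
Some $a\in Q_L$ has $A_w(a+e_j)\ne A_w(a)$. Deleting its coordinates outside $J(w)$ changes neither set, so we may take $a\in Q'$. The second inequality is therefore strict.

For (3), pass from $0$ to $q$ by unit steps in $L$-flat directions. The path stays in $Q_L$, so $A_w$ is constant along it.
\end{proof}

We will have to compare an actual predecessor with the virtual one. They differ only near one face of $M$.

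\begin{definition}
Let $j\in I$ and $0\leq r\leq L$. Two charts $w,w'$ are \emphd{$(j,r,L)$-twins} if $j$ is $L$-flat for both, and $w(a)=w'(a)$ whenever $a_j\geq r$.
\end{definition}

Such charts are also $(j,r',L')$-twins whenever $r\leq r'\leq L'\leq L$.

\begin{lemma}\label{lemma:twins}
Let $w,w'$ be $(j,r,L)$-twins.
\begin{enumerate}
\item The maps $A_w$ and $A_{w'}$ agree on $Q_L$. In particular, $J(w)=J(w')$, and for every $L'<L$ we have $T_{L'}(w)=T_{L'}(w')$ and $\Phi_{L'}(w)=\Phi_{L'}(w')$.
\item If $j\notin J(w)$, then $w=w'$.
\item If $q\in Q_m$ and $r\leq L-m$, then $\sigma^qw,\sigma^qw'$ are $(j,r,L-m)$-twins.
\item If $r<L$, then $\tau_iw,\tau_iw'$ are $(j,r+1,L)$-twins for every $i\in I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Given $a\in Q_L$, let $a'$ be obtained by raising its $j$th coordinate to $L$. Flatness and $L\geq r$ give
\[
 A_w(a)=A_w(a')=A_{w'}(a')=A_{w'}(a),
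\]
which proves (1). If $j\notin J(w)=J(w')$, neither chart depends on the $j$th coordinate, and (2) follows. Part (3) follows from $Q_{L-m}+q\subseteq Q_L$. In (4), flatness is preserved by \eqref{eq:pi}, and $a_j\geq r+1$ implies $\pi_i(a)_j\geq r$.
\end{proof}

\begin{lemma}\label{lemma:firstTwins}
Let $L\geq1$, let $j$ be $L$-flat for $w$, and put $w'=\tau_j\sigma_jw$. Then $T_L(w')\subseteq T_L(w)$, and $w,w'$ are $(j,1,L)$-twins.
\end{lemma}
\begin{proof}
We have $w'=w\circ\rho$, where $\rho(a)=a+e_j$ if $a_j=0$, and $\rho(a)=a$ otherwise. Since $L\geq1$, the map $\rho$ has both properties in \eqref{eq:pi}. Hence every direction that is $L$-flat for $w$ is $L$-flat for $w'$. This applies to $j$, and the two charts agree wherever $a_j\geq1$.
\end{proof}

\section{Outline of the proof}\label{sec:outline}

We color all charts greedily, in an order chosen below. Each chart avoids the colors of its earlier neighbors, so $2n+1$ colors suffice. Consider an edge from $x$ to $f_jx$. If the chart of $f_jx$ comes first, the edge is properly colored. If the chart of $x$ comes first, we need it to have the same color as the virtual predecessor of $w_{f_jx}$. We can arrange this only if $j$ is flat at a sufficiently large scale. The order must therefore put $w_{f_jx}$ first whenever $j$ is not flat.

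Two ingredients define the order. The \emph{level} and a potential take care of the directions that are not flat; they are studied in Section~\ref{sec:levels}. The \emph{schedule}, constructed in Section~\ref{sec:schedule}, breaks the remaining ties. In Section~\ref{sec:virtual} we compare actual and virtual predecessors. Here we state the three resulting lemmas and deduce Theorem~\ref{thm:local}.

\subsection{Scales and levels}

Put
\[
 N=k(n+1)2^{n(n+1)},\qquad \Lambda_{-1}=D_{-1}=0.
\]
For $t=0,\ldots,n$, define the following integers in the order shown:
\begin{equation}\label{eq:scales}
\begin{aligned}
 P_t&=n(\Lambda_{t-1}+1)^n+1, &\qquad
 D_t&=D_{t-1}+NP_t, &\qquad
 S_t&=D_t+1,\\
 E_t&=\Lambda_{t-1}+S_0+\cdots+S_t+1, &
 L_t&=E_t+D_t, &
 \Lambda_t&=L_t+P_t.
\end{aligned}
\end{equation}
Thus $\Lambda_{t-1}<E_t<L_t<\Lambda_t$. The number $D_t$ will bound the depth of the greedy procedure through level $t$, and $S_t$ is a forward shift exceeding this depth.

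For a chart $w$, define its \emphd{potential} and its \emphd{window size} at stage $t$ by
\[
 \varphi_t(w)=\Phi_{\Lambda_{t-1}}(w),\qquad \ell_t(w)=L_t+\varphi_t(w).
\]
Then $0\leq\varphi_t(w)<P_t$ and $L_t\leq\ell_t(w)<\Lambda_t$.

\begin{definition}
The \emphd{level} $\lev(w)$ is the least $t\in\{0,\ldots,n\}$ such that
\[
 |T_{\ell_t(w)}(w)|\leq t.
\]
It exists because $|J(w)|\leq n$. If $t=\lev(w)$, the members of $T_{\ell_t(w)}(w)$ are the \emphd{critical directions} of $w$.
\end{definition}

The window size varies with the potential so that a step in a critical direction cannot bring anything new into the window.

\begin{lemma}\label{lemma:level}
If $\lev(w)=t$ and $j$ is critical for $w$, then
\[
 \lev(\sigma_jw)\leq t\qquad\text{and}\qquad\varphi_t(\sigma_jw)<\varphi_t(w).
\]
\end{lemma}

\subsection{The schedule and the greedy coloring}

The scales \eqref{eq:scales} depend on the number $N$ of values of the schedule. It is therefore essential that $N$ does not depend on the scales, although one schedule has to serve all of them.

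\begin{lemma}\label{lemma:schedule}
There is a map $s$ from charts to $\{1,\ldots,N\}$ with the following properties.
\begin{enumerate}
\item In the setting of Theorem~\ref{thm:local}, $s(w_x)\ne s(w_{f_jx})$ whenever $f_jx\ne x$.
\item If $w,w'$ are $(j,S_t,E_t)$-twins for some $j\in I$ and $0\leq t\leq n$, then $s(w)=s(w')$.
\item The value $s(w)$ is determined by the restriction of $w$ to $Q_{E_n}$.
\end{enumerate}
\end{lemma}

For $0\leq t\leq n$, define the \emphd{priority} of a chart at stage $t$ by
\[
 \omega_t(w)=
 \begin{cases}
 0,&\lev(w)<t,\\
 N\varphi_t(w)+s(w),&\lev(w)\geq t.
 \end{cases}
\]
In the second case, $1\leq\omega_t(w)\leq NP_t$. We define maps $\chi_t$ from charts to $\{0,\ldots,2n\}$ by recursion on $t$, and for fixed $t$ by recursion on $\omega_t$. If $\omega_t(w)=0$, which requires $t\geq1$, put $\chi_t(w)=\chi_{t-1}(w)$. Otherwise put
\begin{equation}\label{eq:greedy}
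 \chi_t(w)=\min\Bigl(\{0,\ldots,2n\}\setminus
 \bigl\{\chi_t(v):v\text{ is a neighbor of }w,\ \omega_t(v)<\omega_t(w)\bigr\}\Bigr).
\end{equation}
Finally, let $\chi=\chi_n$. By construction,
\begin{equation}\label{eq:final}
 \chi(w)=\chi_t(w)\qquad\text{whenever }\lev(w)\leq t.
\end{equation}
Stage $t$ also gives provisional colors to the charts of level greater than $t$, which are recolored later. In this way $\chi_t$ does not involve the test that distinguishes level $t$ from higher levels. That test reads too large a window to be stable under our comparison of twins.

\begin{lemma}\label{lemma:virtual}
Suppose that $\lev(w)=t$ and that $j$ is not critical for $w$. Then $w'=\tau_j\sigma_jw$ satisfies
\[
 \lev(w')=t,\qquad\omega_t(w')=\omega_t(w),\qquad\chi(w')=\chi(w).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Give $x$ the color $\chi(w_x)$. We first check that this is a local rule. Every $\omega_t(w)$ is determined by the restriction of $w$ to $Q_{\Lambda_n}$. The restriction of a neighbor of $w$ to $Q_L$ is determined by the restriction of $w$ to $Q_{L+1}$. Induction along the recursion now shows that $\chi_t(w)$ is determined by the restriction of $w$ to $Q_L$ for
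\[
 L=\Lambda_n+D_{t-1}+\omega_t(w)\leq\Lambda_n+D_t.
\]
So we may take $R=\Lambda_n+D_n$.

Now suppose that $f_jx\ne x$. Write $w=w_x$ and $v=\sigma_jw=w_{f_jx}$, so that $j\in J(w)$. Put
\[
 t=\max\{\lev(w),\lev(v)\}.
\]
By \eqref{eq:final}, the maps $\chi$ and $\chi_t$ agree at $w$ and $v$. Moreover, $\omega_t(w)\ne\omega_t(v)$. If the levels differ, exactly one of these numbers is zero. If the levels agree, the numbers are incongruent modulo $N$ by Lemma~\ref{lemma:schedule}(1).

If $\omega_t(v)<\omega_t(w)$, then $\chi(w)\ne\chi(v)$ by \eqref{eq:greedy}, since $v$ is a neighbor of $w$.

Suppose instead that $\omega_t(w)<\omega_t(v)$. Then $\lev(v)=t$. We claim that $j$ is not critical for $w$. If it were, Lemma~\ref{lemma:level} would give $\lev(v)\leq\lev(w)$, hence $\lev(w)=t$, and then $\varphi_t(v)<\varphi_t(w)$. This would imply $\omega_t(v)<\omega_t(w)$, a contradiction.

In particular $J(v)=A_w(e_j)=A_w(0)$ contains $j$, so $w'=\tau_jv$ is a neighbor of $v$. By Lemma~\ref{lemma:virtual}, the charts $w'$ and $w$ have the same level and the same color. They also have the same priority at stage $t$: both priorities vanish if their level is less than $t$, and otherwise this is part of the lemma. Hence $\omega_t(w')<\omega_t(v)$, and \eqref{eq:greedy} and \eqref{eq:final} give
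\[
 \chi(v)\ne\chi(w')=\chi(w).\qedhere
\]
\end{proof}

\section{The levels}\label{sec:levels}

The point of this section is that a critical direction is already visible at the preceding scale, where the potential is measured.

\begin{proof}[Proof of Lemma~\ref{lemma:level}]
A chart of level $0$ has no critical direction, so $t\geq1$. Since $\ell_{t-1}(w)<\Lambda_{t-1}<\ell_t(w)$, Lemma~\ref{lemma:flat}(1) gives
\[
 T_{\ell_{t-1}(w)}(w)\subseteq T_{\Lambda_{t-1}}(w)\subseteq T_{\ell_t(w)}(w).
\]
By the definition of the level, the first set has at least $t$ elements and the last has at most $t$. The three sets are therefore equal, and $j\in T_{\Lambda_{t-1}}(w)$. Lemma~\ref{lemma:flat}(2) yields $\varphi_t(\sigma_jw)<\varphi_t(w)$.

It follows that $\ell_t(\sigma_jw)+1\leq\ell_t(w)$. Using Lemma~\ref{lemma:flat}(1) again, we obtain
\[
 T_{\ell_t(\sigma_jw)}(\sigma_jw)\subseteq T_{\ell_t(w)}(w).
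\]
The left side thus has at most $t$ elements, which proves $\lev(\sigma_jw)\leq t$.
\end{proof}

\section{The schedule}\label{sec:schedule}

We move a chart forward in its flat directions, one scale at a time, and read the color $c_w$ at the end. Each flatness test is made after the shifts at the smaller scales. Once a shift has removed the difference between two twins, the later tests cannot distinguish them.

\begin{proof}[Proof of Lemma~\ref{lemma:schedule}]
Given a chart $w$, put $w^0=w$. For $u=0,\ldots,n$, define
\[
 U_u=T_{S_u}(w^u),\qquad
 q_u=S_u\sum_{i\in J(w^u)\setminus U_u}e_i,\qquad
 w^{u+1}=\sigma^{q_u}w^u.
\]
By Lemma~\ref{lemma:flat}(3),
\begin{equation}\label{eq:sameJ}
 J(w^u)=J(w)\qquad(0\leq u\leq n+1).
\end{equation}
Each $U_u$ is a subset of $J(w)$. Let $\widehat U_u\subseteq\{1,\ldots,n\}$ record the positions of its elements in the increasing enumeration of $J(w)$. The tuple
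\[
 \bigl(|J(w)|,\ \widehat U_0,\ldots,\widehat U_n,\ c_{w^{n+1}}(0)\bigr)
\]
ranges in a set of size $(n+1)2^{n(n+1)}k=N$. Fix a bijection of this set with $\{1,\ldots,N\}$, and let $s(w)$ be the image of the tuple. The construction reads $w$ only on $Q_{S_0+\cdots+S_n+1}$, which proves (3).

For (1), suppose that $f_jx\ne x$ and $s(w_x)=s(w_{f_jx})$. The sets $A(f_jx)\subseteq A(x)$ have the same size, so they are equal. The two charts then have the same sets $U_u$, and hence the same shifts $q_u$. Put $q=q_0+\cdots+q_n$. Equality of the last entries of the tuples says that
\[
 c(qx)=c(q(f_jx))=c(f_j(qx)).
\]
By \eqref{eq:sameJ}, we have $A(qx)=A(x)$, so $f_j$ moves $qx$. This contradicts the properness of $c$.

For (2), let $w,w'$ be $(j,S_t,E_t)$-twins. By Lemma~\ref{lemma:twins}, they have the same set $J$ of directions at the origin, and they are equal if $j\notin J$. Assume that $j\in J$. For $0\leq u\leq t$, put
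\[
 m_u=E_t-(S_0+\cdots+S_{u-1})\geq S_u+\cdots+S_t+1.
\]
We show by induction on $u\leq t$ that $w^u$ and $(w')^u$ are $(j,S_t,m_u)$-twins, and that they give the same set $U_u$. The first assertion holds for $u=0$. Whenever it holds for $u$, the second follows from Lemma~\ref{lemma:twins}(1), because $S_u<m_u$. The shifts $q_u\in Q_{S_u}$ then agree. If $u<t$, Lemma~\ref{lemma:twins}(3) gives the first assertion for $u+1$.

At $u=t$, the direction $j$ is $m_t$-flat, so $j\notin U_t$. The $j$th coordinate of the common shift $q_t$ is therefore $S_t$. Since $w^t$ and $(w')^t$ agree wherever $a_j\geq S_t$, we get $w^{t+1}=(w')^{t+1}$. All remaining entries of the two tuples coincide.
\end{proof}

\section{Virtual predecessors}\label{sec:virtual}

We now follow the greedy recursion simultaneously for an actual predecessor and the virtual one. Each step of the recursion uses up one unit of the margin provided by \eqref{eq:scales}.

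\begin{proof}[Proof of Lemma~\ref{lemma:virtual}]
Keep $j$ and $t$ fixed. For $0\leq d\leq D_t$, call two charts \emphd{$d$-close} if they are
\[
 (j,\ S_t-d,\ E_t+d)\text{-twins}.
\]
Charts that are $d$-close are $d'$-close for all $0\leq d'\leq d$. If $v,v'$ are $d$-close and $d\geq1$, then Lemma~\ref{lemma:twins} shows that $J(v)=J(v')$, and that both pairs
\begin{equation}\label{eq:pairs}
 (\sigma_iv,\sigma_iv'),\qquad(\tau_iv,\tau_iv')
\end{equation}
are $(d-1)$-close for every $i$.

The direction $j$ is $\ell_t(w)$-flat for $w$. By Lemma~\ref{lemma:firstTwins}, the charts $w,w'$ are $(j,1,\ell_t(w))$-twins. Since $S_t-D_t=1$ and $\ell_t(w)\geq L_t=E_t+D_t$, they are $D_t$-close.

\medskip
\noindent\emph{Claim 1. If $v,v'$ are $0$-close and $u\leq t$, then $\varphi_u(v)=\varphi_u(v')$ and $\omega_u(v)=\omega_u(v')$.}

\smallskip
We have $\Lambda_{u-1}\leq\Lambda_{t-1}<E_t$, so Lemma~\ref{lemma:twins}(1) gives $\varphi_u(v)=\varphi_u(v')$. Hence $\ell_u(v)=\ell_u(v')$ for all $u\leq t$. For $p<t$ we have $\ell_p(v)<\Lambda_p<E_t$, and the same lemma gives
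\[
 T_{\ell_p(v)}(v)=T_{\ell_p(v')}(v').
\]
Thus $\lev(v)<u$ if and only if $\lev(v')<u$. Finally, $s(v)=s(v')$ by Lemma~\ref{lemma:schedule}(2). This proves Claim 1.

\medskip
\noindent\emph{Claim 2. If $u\leq t$ and $v,v'$ are $(D_{u-1}+\omega_u(v))$-close, then $\chi_u(v)=\chi_u(v')$.}

\smallskip
We use induction on $u$, and for fixed $u$ on $\omega_u(v)$. Claim 1 gives $\omega_u(v)=\omega_u(v')$. If this number is zero, then $u\geq1$ and $\chi_u$ agrees with $\chi_{u-1}$ at both charts. The induction hypothesis applies because
\[
 D_{u-1}=D_{u-2}+NP_{u-1}\geq D_{u-2}+\omega_{u-1}(v).
\]
If the number is positive, match the neighbors of $v$ with those of $v'$ as in \eqref{eq:pairs}. Each matched pair is $(D_{u-1}+\omega_u(v)-1)$-close, so its two members have the same priority at stage $u$ by Claim 1. If that priority is less than $\omega_u(v)$, they also have the same value of $\chi_u$ by induction. Thus \eqref{eq:greedy} excludes the same colors for $v$ and $v'$. This proves Claim 2.

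\medskip
Apply the claims to $w,w'$ with $u=t$. Claim 1 gives $\omega_t(w')=\omega_t(w)>0$, so $\lev(w')\geq t$. It also gives $\ell_t(w')=\ell_t(w)$. By Lemma~\ref{lemma:firstTwins},
\[
 |T_{\ell_t(w')}(w')|\leq|T_{\ell_t(w)}(w)|\leq t,
\]
and hence $\lev(w')=t$. Since $D_{t-1}+\omega_t(w)\leq D_t$, Claim 2 gives $\chi_t(w')=\chi_t(w)$. By \eqref{eq:final}, this is the equality $\chi(w')=\chi(w)$.
\end{proof}

\section{Sharpness}

We use the Galvin--Prikry theorem \cite{GP}: every Borel map from the space of infinite subsets of $\N$ to a finite set is constant on the infinite subsets of some infinite set. The argument extends the analysis of the shift graph in \cite{KST}.

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $Y$ be the space of strictly increasing sequences $y\colon\{1,2,\ldots\}\to\N$, identified with their ranges. Choose distinct primes $p_1,\ldots,p_n$, and define
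\[
 (g_jy)(i)=y(p_ji).
\]
The maps $g_j$ commute, and $g_jy$ is a subset of $y$. They define a free action of $\N^n$, by unique factorization and the injectivity of each $y$.

For $1\leq m\leq2n+1$, put $\delta_j=\min\{j,\lfloor m/2\rfloor\}$. On $(\Z/m\Z)\times Y$, define
\[
 f_j(z,y)=(z+\delta_j,\ g_jy).
\]
This action is also free. Let $G_m$ be the generated graph. By induction on its length, a walk of length $l$ from $x$ to $x'$ gives $a,b\in\N^n$ with $ax=bx'$ and $\sum_j(a_j+b_j)=l$. If the walk is closed, freeness gives $a=b$, so $l$ is even. Thus $G_m$ is bipartite.

Suppose that $c$ is a Borel proper coloring of $G_m$ with finitely many colors. Apply the Galvin--Prikry theorem to the map $y\mapsto(c(z,y))_{z\in\Z/m\Z}$, and let $y$ enumerate a homogeneous set. Then
\[
 c(z,y)\ne c(z+\delta_j,g_jy)=c(z+\delta_j,y)
 \qquad(z\in\Z/m\Z,\ 1\leq j\leq n).
\]
For $m=1$ this is impossible, so $\chiB(G_1)=\aleph_0$. For $m\geq2$, the elements $\pm\delta_j$ are exactly the nonzero residues modulo $m$. The $m$ colors $c(z,y)$ are therefore distinct, while the first coordinate is a Borel proper $m$-coloring. Hence $\chiB(G_m)=m$.
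\end{proof}

\end{document}
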